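\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\epsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}
\newtheorem{hyp}{Hypothesis}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}

\title{Orbits homoclinic to a non-resonant elliptic equilibrium\\
in analytic Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:} We construct entire Hamiltonians with a
non-resonant elliptic equilibrium to which a non-trivial orbit converges, in
both directions of time. With six or more degrees of freedom, any rationally
independent frequencies which are not all of the same sign can be prescribed.
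The orbit follows an infinite chain of large normally hyperbolic cylinders.

\begin{center}------\end{center}

A classical problem is to decide how much of the linear stability of an
elliptic equilibrium survives in the nonlinear system. Let us identify
$\R^{2d}$ with $\C^d$, write $z_i=\sqrt{2I_i}\,e^{\mathrm i\theta_i}$ with
$\theta_i\in\T=\R/2\pi\Z$, and consider the equations
$\dot\theta=\partial_IH$, $\dot I=-\partial_\theta H$ for
\begin{equation}\tag{$H$}
H(z)=\omega\cdot I+O(|z|^3),\qquad \omega\in\R^d .
\end{equation}
We ask whether an orbit other than the origin can converge to the origin.
Conservation of energy forbids this when all the $\omega_i$ have the same sign.
When $\omega$ is resonant, there are well-known polynomial examples. The
remaining case is the following one.

\begin{hyp}\label{hyp}
The entries of $\omega$ are rationally independent, and both signs occur among
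them.
\end{hyp}

In this case the actions are first integrals of the Birkhoff normal form at
every order. For generic analytic systems, nearby orbits even remain close to
the origin for doubly exponentially long times \cite{BFN}. Smooth examples which
are nevertheless Lyapunov unstable were given by Douady \cite{D}. Fayad, Marco
and Sauzin \cite{FMS} then built Gevrey symplectic diffeomorphisms of $\R^6$ with
a non-resonant elliptic fixed point which attracts an orbit. Both constructions
use functions with compact support.

In the analytic category, the first Lyapunov unstable examples are due to Fayad
\cite{Fa}. Recently Fayad, Paradela, Saprykina and Seara \cite{FPSS} proved that,
for $d\geq5$, a non-degenerate integrable Hamiltonian with indefinite quadratic
part can be made unstable by a small analytic perturbation which preserves its
normal form up to a given order. In these two works some actions are exact first
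integrals and serve as parameters. The escaping orbits found there lie on
non-zero levels of these integrals, so none of them tends to the equilibrium. To
my knowledge, the existence of an analytic example with a convergent orbit has
remained open, in every dimension and for every non-resonant frequency.

We say that $H$ has \textbf{small homoclinic orbits} if each neighborhood of the
origin contains a full orbit, different from the origin, which tends to the
origin as $t\to+\infty$ and as $t\to-\infty$. A real function on $\R^{2d}$ is
\textbf{entire} if it extends holomorphically to $\C^{2d}$. Smallness of entire
functions refers to uniform convergence on the compact sets of $\C^{2d}$.

\begin{thm}\label{main}
Let $d\geq6$ and let $\omega\in\R^d$ satisfy Hypothesis \ref{hyp}. There exists
an entire Hamiltonian $H=\omega\cdot I+O(|z|^4)$ which has small homoclinic
orbits.
\end{thm}

In particular, $\omega$ may be Diophantine. For all but countably many $t$, the
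time-$t$ map of $H$ near the origin is an analytic symplectic map with a
non-resonant elliptic fixed point which attracts an orbit. The phenomenon also
occurs close to general integrable systems.

\begin{thm}\label{jet}
Let $d\geq8$ and let $\omega\in\R^d$ satisfy Hypothesis \ref{hyp}. There is an
open and dense set $\mathcal Q$ of symmetric matrices with the following
property. If $h(I)$ is analytic near $0$, with $\partial h(0)=\omega$ and
$\partial^2h(0)\in\mathcal Q$, then for each $N$ there are arbitrarily small
entire functions $f=O(|z|^N)$ such that $h+f$ has small homoclinic orbits.
\end{thm}

\begin{thm}\label{five}
Let $d\geq5$, and let $h(I)$ be analytic near $0$, with $h(0)=0$ and with entries
of both signs in $\partial h(0)$. There are arbitrarily small entire functions
$f$ such that $h+f=\omega\cdot I+O(|z|^4)$ for some $\omega$ satisfying
Hypothesis \ref{hyp}, and such that $h+f$ has small homoclinic orbits.
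\end{thm}

A homoclinic orbit implies Lyapunov instability. For $d\geq8$ and non-resonant
frequencies, Theorem \ref{jet} thus replaces the instability obtained in
\cite{FPSS} by a stronger property.

Let us describe the construction. We use $m+2$ degrees of freedom, with $m=4,6,3$
in the three theorems respectively. The perturbation does not depend on the other
angles, and we restrict to the invariant subspace where the other variables
vanish. From now on the variables are $z\in\C^m$, with actions $I\in\R^m$, and
$w_0,w_1\in\C$, with actions $J_\nu=|w_\nu|^2/2$. We take $h(0)=0$, fix
$N\geq10$, and look for $H$ in the form
\begin{equation}\label{form}
H=h(I,J_0,J_1)+f_0(z,w_0)+f_1(z,w_1)+\mu J_0J_1(J_0+J_1)^N,
\end{equation}
where $f_\nu$ is even in $w_\nu$ and vanishes for $w_\nu=0$. As in Arnold's
example \cite{A}, the perturbation does not affect the tori
$$T_I=\{(z,0,0):\ |z_i|^2=2I_i\}.$$
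They carry the linear flow of frequency $\Omega(I)=\partial h_0(I)$, where
$h_0(I)=h(I,0,0)$. The subspaces $M_\nu=\{w_{1-\nu}=0\}$ are invariant as well,
and the two restrictions $K_\nu=H|_{M_\nu}$ can be modified independently of each
other.

A resonance between $w_\nu$ and $z$ makes the tori hyperbolic in $M_\nu$ along a
thin tongue in the space of actions. Two tongues of the same variable $w_\nu$ do
not cross, but a tongue of $w_0$ can cross a tongue of $w_1$. We reach the origin
by using the two kinds in turn. The use of actions to tune a resonance comes from
\cite{Fa}, degrees of freedom which take turns appear in \cite{FMS}, and
sequences of cylinders approaching the equilibrium appear in \cite{FPSS}.

For the cylinders to form a connected chain, each must extend from one crossing
to the next, over a distance much larger than its rate of hyperbolicity $\e$. We
obtain this from the idea by which Bernard \cite{B} constructed large cylinders
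in \textit{a priori} stable systems. One averages at a single frequency, without
following the resonances met along the cylinder. One then multiplies the fast
angles by $\e$, and what has not been averaged becomes a small perturbation of a
uniformly hyperbolic product.

We end this introduction with the limits of the method. It gives no estimate on
the speed of convergence. It does not reach $d\leq4$, and for $d=5$ it does not
allow us to prescribe the frequency.

\section{Averaging}\label{average}

We consider one of the Hamiltonians $K_\nu$, and drop the index $\nu$. We fix a
subgroup $\Lambda\subset\Z^m$ and a non-empty set $S\subset\{1,\dots,m\}$. The
variables $z_S=(z_i)_{i\in S}$ and $w$ will be called the small variables. Set
$$
F=\{I:\ I_i=0\text{ for }i\in S,\ I_i>0\text{ for }i\notin S\},\qquad
|k|_S=\sum_{i\in S}|k_i|,\qquad \partial_k=\partial_J-k\cdot\partial_I .
$$
For $n\in\Z^m$, let $z^{[n]}=\prod_i(2I_i)^{|n_i|/2}e^{\mathrm in_i\theta_i}$,
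which is a monomial in $z,\bar z$. At each finite stage of the construction we
will have
\begin{equation}\label{K}
K=h(I,J)+\sum_k\re\big(t_k\,w^2z^{[-2k]}\big)+J^Ng(z,w).
\end{equation}
The sum is over finitely many $k\in\Lambda$ with $|k|_S\geq N$, the $t_k$ are
complex numbers, and $g$ is a real polynomial which is even in $w$.

\begin{defn}\label{res}
Let $k\in\Lambda$ satisfy $|k|_S\geq N$. A point or a compact smooth arc
$C\subset F$ is \textbf{$k$-resonant} if, for each $I\in C$,
$$
n\cdot\Omega(I)\neq0\ \text{ for all }n\in\Lambda\setminus\{0\},\qquad
\partial_kh(I,0)=0,\qquad\partial_k^2h(I,0)\neq0 .
$$
\end{defn}

We include a detuning parameter $\delta$, which is needed only for Theorem
\ref{five}.

\begin{lem}\label{nf}
Let $C$ be $k$-resonant. After an arbitrarily small change of $t_k$, the
following holds for small $\delta$. There are analytic symplectic coordinates
near $\{I\in C,\,w=0\}$, depending analytically on $\delta$, in which
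$$
K+\delta J=\tilde h(I,J)+\sum_{l\geq1}
\re\Big(\gamma_l(I,J)\big(w^2z^{[-2k]}\big)^l\Big)+R .
$$
The sum is finite, and:
\begin{itemize}
\item the change of coordinates commutes with $w\mapsto-w$, is the identity on
$\{w=0\}$, and differs from the identity by $O((|z_S|+|w|)^{2N})$;
\item $\tilde h(I,0)=h_0(I)$, and $\tilde h-h-\delta J$ vanishes with its
derivatives of order at most two on $F\times\{0\}$;
\item $\gamma_1$ does not vanish on $C\times\{0\}$;
\item $R=O(|w|^{2N})+O\big((|z_S|+|w|)^{20|k|_S}\big)$ on a complex neighborhood
independent of $\delta$.
\end{itemize}
\end{lem}

\begin{proof}
Leave the term $J^Ng$ aside. Expand the rest in Taylor series in the small
variables and in Fourier series in the angles $\theta_i$, $i\notin S$. The
coefficients are analytic functions of $I\in F$. We grade the terms by their
degree in the small variables. Apart from $h+\delta J$, they have degree at least
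$2N+2$, they have positive even degree in $(w,\bar w)$, and their harmonics
$(n,l)$ with respect to $(\theta,\arg w)$ satisfy $n\in\Lambda$. There are
finitely many of them in each degree.

We apply Birkhoff's procedure in the degrees below $20|k|_S$. It preserves the
properties just listed. The divisor of the harmonic $(n,l)$ is
$n\cdot\Omega(I)+l(\partial_Jh(I,0)+\delta)$, with $I\in F$. For $I\in C$ and
$\delta=0$ it equals $(n+lk)\cdot\Omega(I)$, which vanishes only if $n=-lk$.
Finitely many divisors are involved, so all the terms with $n\neq-lk$ can be
removed near $C$ for small $\delta$. The remaining terms have the stated form.
The generating functions are even in $w$, vanish for $w=0$, and have degree at
least $2N+2$. This gives the first two points. It also shows that $J^Ng$ remains
$O(|w|^{2N})$, which gives the last point.

Adding $t$ to $t_k$ does not affect the steps of degree less than $2+2|k|_S$, and
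in that degree it adds a resonant term. So it adds $t$ to the restriction of
$\gamma_1$ to $F\times\{0\}$. For $\delta=0$ the set $\gamma_1(C\times\{0\})$ has
measure zero in $\C$. The third point therefore holds for almost every $t$.
\end{proof}

\section{Normally hyperbolic cylinders and their whiskers}\label{whisk}

In this section the Hamiltonian is $K_0$, $K_1$ or $H$. We call a torus $T_I$,
with all $I_i>0$, \textbf{hyperbolic} if the linearized equation of each variable
$w_\nu$ present in the system has an exponential dichotomy over $T_I$. The nearby
tori are then hyperbolic, and their union is a normally hyperbolic cylinder. The
derivative of the flow grows at most linearly along this cylinder, so the rate
conditions of all orders hold.

We use the following classical facts, see \cite{Fe,HPS,DLS}. The local stable and
unstable manifolds of such a cylinder, and their projections onto the cylinder
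along the strong fibers, are $C^r$ for each $r$, jointly with any smooth
parameters. They persist, and vary continuously in the $C^1$ topology, under
$C^3$-small perturbations of the vector field.

The \textbf{whiskers} $W^s(T_I)$ and $W^u(T_I)$ are the unions of the strong
fibers of the points of $T_I$, extended by the flow. They are Lagrangian and lie
in the energy level of $T_I$. A \textbf{transverse connection} from $T$ to $T'$
is an orbit, outside these tori, along which $W^u(T)$ and $W^s(T')$ meet
transversally within the energy level.

We will always assume the twist condition
\begin{equation}\tag{T}\label{T}
\partial^2h_0(0)\text{ is non-degenerate on }\Omega(0)^\perp ,
\end{equation}
and work so close to $0$ that the same holds at each point $I$ considered. It
means that $\Omega(I)$ and the derivatives of $\Omega$ along the level set of
$h_0$ span $\R^m$. The next lemma is a form of the inclination lemma for tori
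with torsion, see \cite{Ma,Cr}. Our proof uses Shilnikov's boundary value
problem, as in \cite{De}.

\begin{lem}\label{trans}
Let $T_1,T_2,T_3$ be hyperbolic tori of zero energy. Let $\gamma$ and $\gamma'$
be transverse connections from $T_1$ to $T_2$ and from $T_2$ to $T_3$. There is a
sequence of transverse connections $\gamma_n$ from $T_1$ to $T_3$ with
$\gamma_n(0)\to\gamma(0)$ and with the following property. For each $s\in\R$,
the set $\gamma_n((-\infty,s])$ is eventually contained in any neighborhood of
$T_1\cup\gamma((-\infty,s])$, and $\gamma_n([s,\infty))$ is eventually contained
in any neighborhood of $\gamma([s,\infty))\cup T_2\cup\gamma'(\R)\cup T_3$.
\end{lem}

\begin{proof}
The stable and unstable bundles of $T_2$ are sums of line bundles. After passing
to a finite cover near $T_2$, we can assume that they are trivial. Let
$u\in\R^{m-1}$ be coordinates on $\{h_0=0\}$ centered at the action of $T_2$.
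Straighten the invariant manifolds of the cylinder and their fibers, and use
adapted norms. We obtain coordinates $(\theta,u,x,y)$ on the energy level in
which
$$
\dot\theta=\Omega(u)+R_1,\qquad\dot u=R_2,\qquad\dot x=Ax,\qquad\dot y=By .
$$
Here $A,B,R_1,R_2$ are $C^3$ functions of all the variables, and the $R_i$ vanish
on $\{x=0\}$ and on $\{y=0\}$. Moreover $A\xi\cdot\xi\leq-2\lambda|\xi|^2$ and
$B\xi\cdot\xi\geq2\lambda|\xi|^2$ for some $\lambda>0$.

We first look for an orbit on a long interval $[0,t]$ with
$(\theta,u,x)(0)=(\theta_0,u_0,x_0)$ and $y(t)=y_1$, where
$|u_0|,|x_0|,|y_1|\leq\rho$ and $\rho$ is small. Write
$(\theta,u)(s)=(\theta_0+s\Omega(u_0),u_0)+c(s)$, and consider the triples
$(x,y,c)$ for which the norm
$$
\sup_{0\leq s\leq t}\max\big(e^{\lambda s}|x(s)|,\ e^{\lambda(t-s)}|y(s)|,\
e^{\lambda t/2}|c(s)|\big)
$$
is at most $\rho$. Evaluate $A,B,R_1,R_2$ along such a triple, and solve the
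resulting equations for $x$, $y$, $u$ and then $\theta$ with the given data. This
produces a new triple.

The new triple satisfies $|x(s)|\leq\rho e^{-2\lambda s}$, and a variation of
norm $\eta$ of the old triple changes the new $x(s)$ by
$O(\eta\rho se^{-2\lambda s})$. The estimates for $y$ are symmetric. Since $R_i$
vanishes on $\{x=0\}\cup\{y=0\}$, the new $c$ is $O(t^2e^{-\lambda t})$ and its
variation is $O(\eta t^2e^{-\lambda t})$. We have thus defined a contraction, for
small $\rho$ and large $t$. Its derivatives with respect to the data are $O(t)$
in norm, hence so are those of its fixed point. Therefore
\begin{equation}\label{shil}
y(0),\quad x(t),\quad c(t)\quad\text{are }O(e^{-\lambda t/3}),
\text{ together with their first derivatives.}
\end{equation}
This includes the derivative in $t$. Indeed, prolonging the orbit changes $y_1$
at bounded speed, and changes $x(t)$ and $c(t)$ at speed $O(e^{-\lambda t/2})$.

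Choose a point of $\gamma$ on the local stable whisker $\{u=0,y=0\}$ and a point
of $\gamma'$ on the local unstable whisker $\{u=0,x=0\}$, both close to $T_2$.
Through these points take small discs $L^-\subset W^u(T_1)$ and
$L^+\subset W^s(T_3)$, of codimension one in the whiskers and transverse to the
flow. Since the connections are transverse, these discs are graphs
$$
L^-:\ (\theta,x)=(\alpha,X)(u,y),\qquad L^+:\ (\theta,y)=(\beta,Y)(u,x).
$$
Put $t=n+\tau$ and $u_0=v/n$, and let $n\to\infty$ along a sequence for which
$n\Omega(0)$ converges in $\T^m$, say to $\theta_*$. By (\ref{shil}), the
equations which express that the orbit starts on $L^-$ and ends on $L^+$
converge, in $C^1$ on compact sets of the unknowns $(\theta_0,x_0,y_1,v,\tau)$,
to
$$
\theta_0=\alpha(0),\quad x_0=X(0),\quad y_1=Y(0),\quad
\theta_0+\theta_*+\tau\Omega(0)+\partial_u\Omega(0)v=\beta(0).
$$
By the twist condition this system has a non-degenerate solution, which persists
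for large $n$. Non-degeneracy means that the orbits issued from $L^-$ form a
manifold transverse to $L^+$. We thus get transverse connections from $T_1$ to
$T_3$.

Their points on $L^\pm$ converge to the chosen points, which controls the two
unbounded ends. The middle part is controlled by $u_0\to0$ and by the bounds on
$x,y,c$. This proves the last assertion.
\end{proof}

\section{Large cylinders}\label{large}

We return to the setting of Section \ref{average}, and write $|I|=\sum_i|I_i|$.

\begin{defn}
An action $I^0$ is \textbf{good} for $K$ if $T_{I^0}$ is hyperbolic and has a
transverse connection to itself which is contained in $\{|I|+J<2|I^0|\}$.
\end{defn}

By the facts recalled in Section \ref{whisk}, a compact set of good actions
remains good under small perturbations of $K$ which are even in $w$ and vanish
for $w=0$. Let us fix $\kappa\in(0,1]$ and set
$$
s(I)=\sum_{i\in S}I_i,\qquad
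\cK=\{I:\ I_i\geq\kappa s(I)>0\text{ for all }i\in S\}.
$$

\begin{prop}\label{cyl}
Let $C$ be $k$-resonant, and let $t_k$ be adjusted as in Lemma \ref{nf}. Set
$D_\delta(I)=\partial_k\tilde h(I,0)$. There are $\delta_0>0$ and a neighborhood
$U$ of $C$ in $\R^m$ with the following property. For $|\delta|<\delta_0$, and
for each compact smooth path
$$\Gamma\subset\{I\in U\cap\cK:\ D_\delta(I)=0\},$$
there are arbitrarily small polynomials $g'$, even in $w$, such that all the
points of $\Gamma$ are good for $K+\delta J+J^Ng'$.
\end{prop}

What matters is that $U$ contains all of $C$ and does not depend on $\delta$,
although the hyperbolicity tends to zero with $s(I)$. Note also that $D_\delta$
and $\partial_kh(\cdot,0)+\delta$ have the same value and the same differential
at the points of $F$.

\begin{proof}
\textit{Rescaling.} In the coordinates of Lemma \ref{nf}, we make the symplectic
change of variables
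$$w=e^{\mathrm ik\cdot\theta}\zeta,\qquad P=I+kJ .$$
The Hamiltonian becomes $\bar K(P,\zeta)+R(\theta,P,\zeta)$, where
$$
\bar K=\tilde h(I,J)+\sum_{l\geq1}\re\Big(\gamma_l(I,J)\,\zeta^{2l}
\prod_i(2I_i)^{l|k_i|}\Big),\qquad I=P-kJ,\quad J=|\zeta|^2/2 .
$$
Let $I^0\in\cK$ be close to $C$, with $D_\delta(I^0)=0$. Set
$$
s=s(I^0),\qquad b=\tfrac12\partial_k^2\tilde h(I^0,0),\qquad
\e=|\gamma_1(I^0,0)|\prod_i(2I_i^0)^{|k_i|}.
$$
All the estimates below are uniform in $I^0$ and $\delta$. The numbers $|b|$ and
$\e/s^{|k|_S}$ are bounded above and away from zero. In particular $\e/s\to0$ as
$s\to0$. After rotating $\zeta$ by a constant angle, we can assume that
$\gamma_1(I^0,0)$ is real and has the sign of $b$. Following \cite{B}, we rescale
the angles together with the time:
$$
\tau=\e t,\qquad\vartheta=\theta/q,\qquad P=I^0+\e^2p,\qquad
\zeta=\sqrt\e\,Z,\qquad Z=X+\mathrm iY,
$$
where $q$ is the integer part of $1/\e$. We regard $\vartheta$ as a point of
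$\T^m$, which amounts to passing to a finite cover.

Let $p,X,Y$ vary in a bounded complex domain. Since $D_\delta(I^0)=0$, we have
$$\tilde h(P-kJ,J)=h_0(P)+bJ^2+O(\e^3).$$
The coefficient of $\zeta^2$ in $\bar K$ is $\pm\e(1+O(\e/s))$, and the terms
with $l\geq2$ are $O(\e^4)$. Hence
$$
\e^{-2}\big(\bar K-h_0(P)\big)=E(Z)+O(\e/s),\qquad
E(Z)=\tfrac b4|Z|^4+\operatorname{sign}(b)(X^2-Y^2).
$$
The bound $\bar K-h_0(P)=O(\e)$ holds for $P$ in a complex ball around $I^0$ of
radius comparable to $s$. So $\partial_P\bar K=\Omega(I^0)+O(\e/s)$. None of
these terms depends on $\vartheta$.

The remainder satisfies $R=O(\e^N)+O(s^{10|k|_S})=O(\e^{10})$ for $\theta$ in a
fixed complex strip. By Cauchy's estimates, its contributions to
$d\vartheta/d\tau$, $dp/d\tau$ and $dZ/d\tau$ are $O(\e^8)$, $O(\e^7)$ and
$O(\e^8)$. Each derivative in $\vartheta$ costs a factor $q\leq1/\e$. It follows
that, on $\T^m\times\{|p|\leq2\}\times\{|Z|\leq L\}$ for any fixed $L$, the $C^3$
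distance from the rescaled vector field to the product
\begin{equation}\label{model}
d\vartheta/d\tau=\Omega(I^0),\qquad dp/d\tau=0,\qquad
dZ/d\tau=\mathrm i\nabla E(Z)
\end{equation}
tends to zero with $s$.

\medskip\noindent\textit{The whiskers.} The fields (\ref{model}) belong to a
compact family, and $\{Z=0\}$ is normally hyperbolic for each of them. The level
$\{E=0\}$ is a figure eight. Its upper loop crosses $\{X=0\}$ transversally at
$Y_*=2/\sqrt{|b|}$.

Cut off the difference between the two fields outside $\{|p|\leq1\}$ and make $p$
periodic, so that the persistence theorem applies to a compact manifold. When $s$
is small, we conclude that $T_{I^0}$ is hyperbolic. Moreover, up to the section
$\Pi=\{X=0,\ Y\text{ near }Y_*\}$, the upper branches of its whiskers are
$C^1$-close to the products of $\T^m\times\{p=0\}$ by the two halves of the loop.
They are thus not affected by the cutoff. On these branches $|I|+J=|I^0|+o(s)$ in
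the original coordinates, so that $|I|+J<2|I^0|$. We choose $U$ and $\delta_0$ so
that all this holds.

The two branches cut $\Pi$ along graphs over $\theta\in\T^m$, with
$P$-components $P^u(\theta)$ and $P^s(\theta)$. The symplectic form restricts to
$dP\wedge d\theta$ on $\Pi$. The whiskers are Lagrangian and retract onto
$T_{I^0}$, so the forms $P^ud\theta$ and $P^sd\theta$ are closed and both have
cohomology class $I^0$. Hence
$$P^u-P^s=d\sigma$$
for a function $\sigma$ on $\T^m$. This is the usual splitting potential, see
\cite{LMS}. The derivative of the Hamiltonian with respect to $Y$ does not vanish
on $\Pi$, so $Y$ is determined there by $(\theta,P)$ and the energy. Each
non-degenerate critical point of $\sigma$ therefore gives a transverse connection
from $T_{I^0}$ to itself.

\medskip\noindent\textit{Transversality.} It remains to make the minima of
$\sigma$ non-degenerate for all $I^0\in\Gamma$ at once. We combine the parametric
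argument of \cite{Z} with the fact, also used in \cite{BKZ}, that degenerate
minima have codimension two.

Add $aG$ to the Hamiltonian, where $a\in\R$ and $G=J^Ng'$. The first variation of
a whisker is a closed one-form on it. This form vanishes on the fixed torus, so
it equals $d\phi$ for a function $\phi$ which is zero on the torus. The energy of
the whisker does not change, hence the derivative of $\phi$ along the flow is
$-G$. Let $\gamma^u_\theta$ and $\gamma^s_\theta$ be the orbits of the two
whiskers which cross $\Pi$ at time $0$ with angle $\theta$. Up to a constant, we
get
\begin{equation}\label{mel}
\partial_a\sigma(\theta)|_{a=0}=-\int_{-\infty}^0G(\gamma^u_\theta(t))\,dt
-\int_0^\infty G(\gamma^s_\theta(t))\,dt .
\end{equation}
Along these half-orbits $J$ decays exponentially and the derivatives in $\theta$
are bounded. So the right-hand side is continuous from $g'\in C^3$ to
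$C^3(\T^m)$.

The band $\{\gamma^u_\theta(t):\ \theta\in\T^m,\ -2\leq\e t\leq-1\}$ is embedded.
It lies at positive distance from $\{w=0\}$, from the stable half-orbits, and
from the images of all the half-orbits under $w\mapsto-w$. We can therefore obtain
any smooth function of $\theta$ in (\ref{mel}) with a smooth even $G$ supported
near this band and its mirror image. Approximating $G/J^N$ by even polynomials,
we see that the variations produced by polynomials $g'$ are dense in $C^3(\T^m)$.

Let $r\in[0,1]$ be the parameter of $\Gamma$. For a unit vector $v\in\R^m$, set
$$
\Psi(g';r,\theta,v)=\big(d\sigma(\theta),\ d^2\sigma(\theta)v,\
d^3\sigma(\theta)(v,v,v)\big)\in\R^{2m+1}.
$$
By density and compactness, there is a finite-dimensional space $V$ of even
polynomials such that $\partial_{g'}\Psi:V\to\R^{2m+1}$ is onto for all
$(r,\theta,v)$ and all small $g'\in V$. The variables $(r,\theta,v)$ range over a
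manifold of dimension $2m$. Hence $\Psi^{-1}(0)$ has dimension $\dim V-1$, and
its projection to $V$ has measure zero. At a degenerate minimum of $\sigma$, the
map $\Psi$ vanishes for some $v$. For almost every small $g'\in V$, all the minima
are thus non-degenerate for all $r$.
\end{proof}

\section{Chains of cylinders}

We write $\nu(j)\in\{0,1\}$ for the parity of $j$.

\begin{prop}\label{chain}
Let $H$ have the form (\ref{form}) and satisfy (\ref{T}). Let $\Gamma_j$,
$j\geq1$, be compact paths in $\{h_0=0\}$ which converge to $0$. Assume that
$\Gamma_j$ meets $\Gamma_{j+1}$, and that all the points of $\Gamma_j$ are good
for $K_{\nu(j)}$. Then $H$ has small homoclinic orbits for all but countably many
values of $\mu$.
\end{prop}

\begin{proof}
Let $T_j$ be the torus of a point of $\Gamma_j\cap\Gamma_{j+1}$. It is hyperbolic
for both $K_0$ and $K_1$, hence for $H$.

Transversality is an open condition. So any two tori of zero energy whose actions
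are close enough to a given point of $\Gamma_{j+1}$ are joined by a transverse
connection of $K_{\nu(j+1)}$, close to the homoclinic one. Applying Lemma
\ref{trans} finitely many times along $\Gamma_{j+1}$, we get transverse
connections of $K_{\nu(j+1)}$ from $T_j$ to $T_{j+1}$ and from $T_{j+1}$ to
$T_j$. These two orbits and these two tori lie in an open ball $B_j$ centered at
the origin, and we can take the $B_j$ decreasing, with radii tending to zero. All
these objects are independent of $\mu$.

We now make the connections transverse for $H$. Let $\gamma$ be one of them, say
in $M_0$. Since $H$ is even in $w_1$, the linearized flow along $\gamma$ is the
sum of that of $K_0$ and of a planar Hamiltonian equation
$$
\dot w_1=L(t)w_1+\mathrm i\mu\,a(t)w_1,\qquad a(t)=J_0(\gamma(t))^{N+1}>0,
$$
where $a$ decays exponentially at $\pm\infty$. This equation has a line of
solutions $\R u_-$ which decay at $-\infty$, and a line $\R u_+$ of solutions
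which decay at $+\infty$. Both depend smoothly on $\mu$. The connection is
transverse for $H$ if and only if $W(\mu)=\det(u_-,u_+)\neq0$. At a zero of $W$
we can normalize $u_-=u_+=u$, and then
$$
\frac d{dt}\det(\partial_\mu u_-,u)=-a|u|^2,\qquad
\frac d{dt}\det(u,\partial_\mu u_+)=a|u|^2 .
$$
Integrating over $(-\infty,0]$ and $[0,\infty)$ respectively gives
$W'(\mu)=-\int_\R a|u|^2dt\neq0$. The zeros of $W$ are thus isolated. Outside a
countable set of values of $\mu$, all our connections are transverse for $H$.

Fix such a $\mu$ and an index $i$. Lemma \ref{trans}, applied to
$T_i,T_{i+1},T_i$, gives a transverse connection $\gamma_i\subset B_i$ from $T_i$
to itself. Let $O$ be an open ball around $\gamma_i(0)$ whose closure does not
contain the origin, and set $t_i=0$. For $n\geq i$ we construct times $t_n$ and
transverse connections $\gamma_n$ from $T_n$ to itself such that
$$
\gamma_n(0)\in O,\qquad
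\gamma_n(t)\in B_j\quad\text{for }|t|\geq t_j,\quad i\leq j\leq n .
$$
Given $\gamma_n$, we use Lemma \ref{trans} to append the connection from $T_n$ to
$T_{n+1}$. We then use it with time reversed to prepend the connection from
$T_{n+1}$ to $T_n$. Both connections lie in $B_n$, so the conditions with
$j\leq n$ are preserved. The resulting orbit $\gamma_{n+1}$ is asymptotic to
$T_{n+1}\subset B_{n+1}$ in both directions, which allows us to choose $t_{n+1}$.

An accumulation point of the sequence $\gamma_n(0)$ is different from the origin.
Its orbit lies in $\overline{B_j}$ for $|t|\geq t_j$, for every $j\geq i$. This
orbit is homoclinic to the origin and contained in $\overline{B_i}$, and $i$ was
arbitrary.
\end{proof}

In the last two sections, $f_0$ and $f_1$ are obtained by a sequence of
polynomial changes, each of which can be taken arbitrarily small. At each stage
finitely many open conditions have been obtained, such as the goodness of the
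paths already built. We always take the later changes so small that their sum
preserves these conditions, and that the series converge to entire functions as
small as we wish.

\section{Proof of Theorems \ref{main} and \ref{jet}}

We take $S=\{1\}$, $\kappa=1$ and $\delta=0$, so that $\cK=\{I_1>0\}$. Each of
the two subsystems has its own group $\Lambda_\nu$. We set $\cF=F\cap\{h_0=0\}$.

\begin{lem}\label{stair}
Assume (\ref{T}). Let $C_j\subset\cF$, $j\geq1$, be compact smooth arcs which
converge to $0$, and such that:
\begin{itemize}
\item $C_j$ is $k^j$-resonant for the variable $w_{\nu(j)}$, and the restriction
$d_j$ of $\partial_{k^j}h$ to $\cF$ has no critical point on $C_j$;
\item $C_j$ and $C_{j+1}$ have a common endpoint $c_j$, at which the
differentials of $d_j$ and $d_{j+1}$ are independent.
\end{itemize}
Then there are arbitrarily small entire functions $f$, vanishing to order $N$ at
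the origin, such that $h+f$ has small homoclinic orbits.
\end{lem}

\begin{proof}
Applied to $C_j$ and to the current $K_{\nu(j)}$, Proposition \ref{cyl} gives a
function $D^j$ and a neighborhood $U_j$. We take $U_j$ within distance $1/j$ of
$C_j$. By the first assumption, $\{D^j=0,\,h_0=0\}$ is a manifold near $C_j$, on
which $I_1$ is a submersion. Since $C_j$ is connected, the points of this manifold
which satisfy $I_1>0$ and are close enough to $C_j$ all belong to the same
component $\Sigma_j$ of
$$\{I\in U_j:\ D^j=0,\ h_0=0,\ I_1>0\}.$$
By the second assumption, $I_1$ is also a submersion on $\{D^j=D^{j+1}=h_0=0\}$
near $c_j$. Hence $\Sigma_j$ meets $\Sigma_{j+1}$.

Start with $f_0=f_1=0$, construct $\Sigma_1$, and choose $x_0\in\Sigma_1$. At
step $j$ we have $\Sigma_j$ and a point $x_{j-1}\in\Sigma_j$. We construct
$\Sigma_{j+1}$, which changes only $K_{\nu(j+1)}$. We choose
$x_j\in\Sigma_j\cap\Sigma_{j+1}$ and a smooth path $\Gamma_j\subset\Sigma_j$ from
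$x_{j-1}$ to $x_j$. We then make $\Gamma_j$ good by Proposition \ref{cyl}, which
changes only $K_{\nu(j)}$. Both Hamiltonians keep the form (\ref{K}), so the
induction continues. In the limit, Proposition \ref{chain} applies, and we take
$\mu$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After permuting the variables, and replacing $H$ by $-H$ if necessary, we can
assume that $\omega_2<0$ and $\omega_3,\omega_4>0$. We take $m=4$,
$\Lambda_0=\Lambda_1=\Z^2\times\{0\}$, and
$$
h=\sum_{i=1}^4\omega_iI_i+\tfrac12(I_1^2+I_3^2+I_4^2)
+(\omega_5+I_3)J_0+(\omega_6+I_4)J_1 .
$$
Then $\Omega=(\omega_1+I_1,\omega_2,\omega_3+I_3,\omega_4+I_4)$, and (\ref{T})
holds. The surface $\cF$ is a graph over the quadrant $I_3,I_4>0$. On $\cF$, the
first two frequencies are the rationally independent constants
$\omega_1,\omega_2$.

The numbers $k_1\omega_1+k_2\omega_2$ with $|k_1|\geq N$ are dense in $\R$. So
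there are numbers $a_j$, $j\geq0$, which decrease strictly to $0$, and vectors
$k^j\in\Lambda_0$ with $|k^j_1|\geq N$, such that
$$\omega_{5+\nu(j)}+a_j=k_1^j\omega_1+k_2^j\omega_2 .$$
We have $d_j=I_{3+\nu(j)}-a_j$ and $\partial^2_{k^j}h=(k_1^j)^2\neq0$. The arcs
$$
C_j=\{I\in\cF:\ I_{3+\nu(j)}=a_j,\quad a_{j+1}\leq I_{4-\nu(j)}\leq a_{j-1}\}
$$
satisfy the assumptions of Lemma \ref{stair}. If $d>6$, we add harmonic
oscillators with the remaining frequencies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jet}]
We order the variables so that $\omega_2\omega_3<0$, and take $m=6$, $J_0=I_7$,
$J_1=I_8$. Let $(e_i)$ be the standard basis and $Q=\partial^2h(0)$. For
$\nu=0,1$, set
$$
\Lambda_\nu=\Z e_1+\Z e_{2+\nu},\qquad
\alpha_\nu=\Omega_1/\Omega_{2+\nu},\qquad
\beta_\nu=\partial_{J_\nu}h(\cdot,0,0)/\Omega_{2+\nu}.
$$
We define $\mathcal Q$ by three conditions:
\begin{itemize}
\item the twist condition (\ref{T}) holds;
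\item $Q(v_\nu,v_\nu)\neq0$ for $v_\nu=e_1-\alpha_\nu(0)e_{2+\nu}$, $\nu=0,1$;
\item $(\alpha_0,\beta_0,\alpha_1,\beta_1)$ are local coordinates at $0$ on the
four-dimensional manifold $\{I_1=0,\,h_0=0\}$.
\end{itemize}
Each condition says that a polynomial in $Q$ does not vanish. For the first two,
this polynomial is clearly non-zero. For the third, let $q_i\in\R^5$ consist of
the entries $Q_{il}/\omega_i$, $2\leq l\leq6$. The condition is the independence
of
$$(\omega_2,\dots,\omega_6),\quad q_2-q_3,\quad q_1-q_2,\quad q_7-q_2,\quad
q_8-q_3 .$$
The first two vectors are independent if the block $(Q_{il})_{2\leq i,l\leq6}$ is
the identity, and $q_1,q_7,q_8$ can then be chosen freely. So $\mathcal Q$ is open
and dense.

Fix a large $N'\geq N$. Call a pair $(\alpha,\beta)$ admissible if $\alpha$ is
irrational and $\beta=k_1\alpha+k'$ for integers $k_1,k'$ with $|k_1|\geq N'$.
Admissible pairs are dense in $\R^2$. Consider an arc of $\cF$ close to $0$ on
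which $(\alpha_\nu,\beta_\nu)$ is constant and admissible, and put
$k=k_1e_1+k'e_{2+\nu}$. We have
$$\partial_kh=\Omega_{2+\nu}\,(\beta_\nu-k_1\alpha_\nu-k').$$
Moreover $k/k_1$ is close to $v_\nu$, so $k_1^{-2}\partial_k^2h$ is close to
$Q(v_\nu,v_\nu)\neq0$. The arc is therefore $k$-resonant for $w_\nu$.

Since $\omega_2\omega_3<0$, the set $\cF$ contains a path which tends to $0$.
Cover it by a sequence of open coordinate boxes contained in $\cF$ and converging
to $0$, each of which meets the next. In each intersection of consecutive boxes,
choose a point at which both pairs are admissible and differ from those of the
preceding point. Join each of these points to the next by two segments in their
common box, keeping first $(\alpha_1,\beta_1)$ and then $(\alpha_0,\beta_0)$
constant. By the formula for $\partial_kh$, these segments satisfy the
assumptions of Lemma \ref{stair}.
\end{proof}

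\section{Proof of Theorem \ref{five}}

We take $m=3$, $S=\{1,2,3\}$, $\Lambda=\Z^3$ and $C=F=\{0\}$. The resonances are
now placed at the origin itself and then detuned, and we use that the
neighborhood $U$ in Proposition \ref{cyl} does not depend on $\delta$.

Order the variables so that $\Omega(0)$ has entries of both signs. Add to $h$ a
small polynomial of degree two in $I$, so that these entries are rationally
independent and (\ref{T}) holds. Set $Q=\partial^2h_0(0)$. In the plane
$\Omega(0)^\perp$, choose two independent vectors $v_0,v_1$ with positive entries
and with $Q(v_\nu,v_\nu)\neq0$. Take $\kappa$ so small that they are interior to
the convex cone $\cK$. Let $u_\nu\in\Omega(0)^\perp$ be a unit vector with
$Q(u_\nu,v_\nu)=0$. By (\ref{T}), we have $Q(u_\nu,u_\nu)\neq0$.

Let $\lambda$ be the current frequency of $w_\nu$ at the origin, and let
$\eta>0$. For all large $t$ there is an integer vector $k=tu_\nu+O(1)$ with
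$|k\cdot\Omega(0)-\lambda|<\eta$. Indeed, an integer point $k'$ nearest to
$tu_\nu$ has $k'\cdot\Omega(0)$ bounded. Since $\Z^3\cdot\Omega(0)$ is dense, we
can correct $k'$ by an element of a finite set which does not depend on $t$.

Add $(k\cdot\Omega(0)-\lambda)J_\nu$ to $h$. For large $t$ the origin is then
$k$-resonant, because $\partial_k^2h(0)=t^2Q(u_\nu,u_\nu)+O(t)$. We apply
Proposition \ref{cyl}, and call this whole operation \textbf{tuning} $w_\nu$. It
is an arbitrarily small change of $K_\nu$. We have
$$D_\delta(0)=\delta,\qquad dD_0(0)=-tQ(u_\nu,\cdot)+O(1).$$
So, after reducing $U$ and $\delta_0$, the sets
$$\Sigma(\delta)=\{I\in U:\ D_\delta=0,\ h_0=0\}$$
are smooth arcs which depend smoothly on $\delta$, and whose tangents are as
close as we wish to $\R v_\nu$. We orient them by $v_\nu$. Once such an arc has
entered $\cK$, it stays in $\cK$. The arc $\Sigma(0)$ passes through $0$, and its
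positive half $\Sigma^+$ lies in the interior of $\cK$.

We tune $w_1$ and $w_0$ alternately. The $j$-th tuning concerns $w_{\nu(j)}$ and
produces arcs $\Sigma_j(\delta)$ and $\Sigma_j^+$, which we take inside
$\{|I|<1/j\}$. At the beginning of step $j$, we assume that the $j$-th tuning has
been made, and that $\Sigma_j^+$ crosses the good arc $\Gamma_{j-1}$
transversally in the surface $\{h_0=0\}$, at an interior point of $\Gamma_{j-1}$.
For $j=1$ we let $\Gamma_0$ be any arc crossing $\Sigma_1^+$ in this way; it need
not be good.

We first make the $(j+1)$-th tuning. The arcs $\Sigma_j(0)$ and $\Sigma_{j+1}(0)$
are transverse at $0$. For small $\delta$, the arc $\Sigma_j(\delta)$ thus
crosses $\Sigma_{j+1}(0)$ transversally at a point $y(\delta)$, with $y(0)=0$.
Since $D_\delta(0)=\delta$, we have $y'(0)\neq0$. For one sign of $\delta$, the
point $y(\delta)$ therefore belongs to $\Sigma_{j+1}^+$. We choose $\delta$ of
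this sign, and so small that $\Sigma_j(\delta)$ still crosses $\Gamma_{j-1}$.

Let $\Gamma_j$ be the part of $\Sigma_j(\delta)$ which starts slightly before
$y(\delta)$ and ends on $\Gamma_{j-1}$. It is contained in $\cK$. We add
$\delta J_{\nu(j)}$ to $h$, and make $\Gamma_j$ good by Proposition \ref{cyl}.
This does not change $K_{\nu(j+1)}$, so the assumptions of step $j+1$ hold.

It remains to make the limit frequency non-resonant. Enumerate the non-zero
vectors of $\Z^5$. At step $j$, the number $\delta$ is free in an interval. We
choose it so that the current frequency vector is not orthogonal to any of the
first $j$ vectors whose entry along $J_{\nu(j)}$ is non-zero. These are open
conditions, and we preserve them afterwards. The vectors whose entries along
$J_0$ and $J_1$ both vanish are handled by the choice of $\Omega(0)$. The five
limit frequencies are thus rationally independent. If $d>5$, a small change of
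the remaining frequencies gives Hypothesis \ref{hyp}, and does not affect the
invariant subspace in which we work.

The limit Hamiltonian has the form (\ref{form}), and the arcs $\Gamma_j$ satisfy
the assumptions of Proposition \ref{chain}. A suitable small $\mu$ gives the
theorem. \qed

\end{document}
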